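\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lsp}{span}
\DeclareMathOperator{\proj}{proj}

\begin{document}

\title[Observability from Sets of Positive Measure]{Observability of Schr\"odinger Propagators on Tori\\ from Sets of Positive Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

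\begin{abstract}
We prove the conjecture of Burq and Zhu that, in every dimension, a toral Schr\"odinger propagator with a bounded potential can be observed from any space-time set of positive measure. The result holds on all flat tori and for some unbounded potentials. The main step is a periodic Strichartz estimate with no loss of derivatives, for an exponent $p>2$ depending only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T$ be the quotient of $\R^d$, $d\ge1$, by an arbitrary lattice, equipped with its Haar probability measure. Let $\Gamma$ be the lattice of all $k$ such that $e^{ik\cdot x}$ is defined on $\T$. To a real potential $V$ on $\T$ we associate the operator $\cH_V=-\Delta+V$ and the propagator $\cU_V(t)=e^{-it\cH_V}$.

\subsection{Observability and Applications}

Burq and Zhu \cite[Conjecture~1.1]{BZ} conjectured that, on the standard torus and for bounded $V$, the norm of a solution on any set of positive measure controls the norm of its initial data. They proved this for $d=1$, and in higher dimensions under approximation hypotheses on the potential and on the set. We prove the full conjecture.

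\begin{theorem}\label{thm:obs}
For every $d\ge1$ there exists $r_d<\infty$ with the following property. If $V\in L^{r_d}(\T)$ is real, in particular if it is real and bounded, and if $\Omega\subset\R\times\T$ has positive measure, then
\[
\|u_0\|_{L^2(\T)}\le C_{\T,V,\Omega}\|\cU_Vu_0\|_{L^2(\Omega)}\qquad\text{for all }u_0\in L^2(\T).
\]
\end{theorem}

The constant is also uniform in the Floquet parameter (Theorem~\ref{thm:gram}). By the Floquet--Bloch decomposition, the same estimate therefore holds on $\R^d$ when $V$ and $\Omega$ are periodic in $x$ with respect to a common lattice.

\subsubsection{Exact Controllability}
The usual duality between observation and control gives the following statement.

\begin{corollary}
Let $V$ be as above and let $\Omega\subset[0,T]\times\T$ have positive measure. For all $u_0,u_1\in L^2(\T)$, there exists $F\in L^2(\Omega)$ such that the solution of $i\partial_tu=\cH_Vu+\one_\Omega F$, $u(0)=u_0$, satisfies $u(T)=u_1$.
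\end{corollary}

\subsubsection{Eigenfunctions and Cantor--Lebesgue Theorems}
Taking $\Omega=[0,1]\times\omega$, and then using Egorov's theorem, we obtain \cite[Conjecture~1.4]{BZ} and its pointwise form.

\begin{corollary}\label{cor:eig}
Let $V$ be as above and let $\omega\subset\T$ have positive measure. All eigenfunctions of $\cH_V$ satisfy $\|f\|_{L^2(\T)}\le C_{\T,V,\omega}\|f\|_{L^2(\omega)}$. A sequence of eigenfunctions which tends to zero pointwise on $\omega$ tends to zero in $L^2(\T)$.
\end{corollary}

For instance, if $\sum_{|k|^2=n}c_ke^{ik\cdot x}\to0$ on a set of positive measure, then $\sum_{|k|^2=n}|c_k|^2\to0$. This is due to Zygmund \cite{Z72} for $d=2$, and to Connes \cite{Co} for open sets.

\subsection{Strichartz Estimates without Loss}

Theorem~\ref{thm:obs} rests on the following bound.

\begin{theorem}\label{thm:str}
For every $d\ge1$ there exists $p_d>2$ such that, for every flat torus $\T$ of dimension $d$ and every bounded interval $I$,
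\[
\|e^{it\Delta}u_0\|_{L^{p_d}(I\times\T)}\le C_{\T,I}\|u_0\|_{L^2(\T)}.
\]
\end{theorem}

We take $1/r_d=1/2-1/p_d$, after decreasing $p_d$ so that $r_d>d$. By H\"older's inequality, on the standard torus the multiplier space $Y_0$ of \cite{BZ} contains $L^{r_d}_{t,x}$. This proves \cite[Conjecture~1.9]{BZ}. It also shows that the hypothesis on the observation in their main criterion \cite[Theorem~2.1]{BZ} is met by every set of positive measure.

\begin{corollary}
For $V$ as above, the eigenfunctions of $\cH_V$ satisfy $\|f\|_{L^{p_d}}\le C_{\T,V}\|f\|_{L^2}$. Every quantum limit of $\cH_V$ has a density in $L^{p_d/2}(\T)$ which is positive almost everywhere.
\end{corollary}

Indeed, the bound follows from Lemma~\ref{lem:pert}. It turns weak-$*$ limits of normalized densities $|f_n|^2$ into weak limits in $L^{p_d/2}$, to which Corollary~\ref{cor:eig} passes.

Bourgain \cite{B93} conjectured that, on the standard torus, Theorem~\ref{thm:str} holds for all $p<2(d+2)/d$. We do not reach this range: our exponent is effective, but very close to $2$.

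\subsection{Strategy of Proof}

Let $\rho=|u|^2$ be the density of a normalized free wave, and let $A$ be the largest value of $\int\rho^{1+\ep}$ when the frequencies of $u$ lie in a given finite set. If $\int\rho^{1+\ep}$ is close to $A$ and $A$ is large, the positivity of $\rho$ forces a weighted Littlewood--Paley energy of $\rho$ to be at least of order $A/\ep$. We show that this energy is $O(A/(\ep|\log\ep|))$.

\subsubsection{Directional Decomposition}
We treat one narrow cone of spatial frequencies of $\rho$ at a time. Its contribution is a sum of products $u_a\overline{u_b}$, where the frequencies of the two factors differ roughly in the direction of the cone. A weighted orthogonality estimate handles all of them, except for a family of pairs with comparable masses and controlled total mass.

\subsubsection{Overlaps}
For each remaining pair, the two waves have different velocities in the direction of the cone. We deduce that their overlap has small energy in that cone. Where the sum of the overlaps is not too small relative to $\rho$, the density $\rho$ inherits this property. Elsewhere, a packing estimate bounds the products directly.

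\subsubsection{Induction on Sublattices}
By Theorem~\ref{thm:str}, the observability Gramian is a norm limit of band matrices. Its limits at high frequency are Gramians attached to sublattices of lower rank, which allows an induction. On the standard torus, this step can be replaced by \cite[Theorem~1.8]{BZ}.

\subsection{Historical Review and Comparison}

\subsubsection{Observability}
Table~\ref{tab} lists the closest earlier results; see \cite{BZ} for a longer history and \cite{LY} for recent quantitative estimates from open sets. To our knowledge, the case of a bounded potential was unsettled for $d\ge4$ even for open $\Omega$, and the case of a general $\Omega$ was unsettled for $d\ge2$ even for $V=0$.

\begin{table}[htb]\small
\begin{tabular}{c|c|c|c}
Reference & $d$ & Potential & Domain\\ \hline
Anantharaman--Maci\`a \cite{AM} & $\ge1$ & Riemann integrable & open\\
Bourgain--Burq--Zworski \cite{BBZ} & $2$ & $L^2$ & open\\
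Bourgain \cite{B14} & $3$ & $L^\infty$ & open\\
Burq--Zworski \cite{BZw} & $2$ & $0$ & $[0,T]\times\omega$, $|\omega|>0$\\
Le Balc'h--Martin \cite{LM} & $2$ & $L^\infty$ & $[0,T]\times\omega$, $|\omega|>0$\\
Burq--Zhu \cite{BZ} & $1$ & $L^2$ & $|\Omega|>0$\\
Burq--Zhu \cite{BZ} & $\ge1$ & $L^q\cap Y_0$ & $\one_\Omega\in Y_0\setminus\{0\}$\\ \hline
Theorem~\ref{thm:obs} & $\ge1$ & $L^{r_d}\supset L^\infty$ & $|\Omega|>0$
\end{tabular}
\caption{Observability on tori.}\label{tab}
\end{table}

\subsubsection{Integrability Bounds}
Zygmund \cite{Z74} proved uniform $L^4$ bounds for waves when $d=1$ and for eigenfunctions when $d=2$. These were recently extended to all $p<6$, by Deng, Fan, Guo, Guo and Luo \cite{DFGGL} and by Xie and Zhang \cite{XZ} respectively. For waves of frequency at most $N$ and $p\le2(d+2)/d$, decoupling \cite{BD} gives a loss $N^{o(1)}$ in every dimension. For $d=2$, Herr and Kwak \cite{HK} and Wang and Xiong \cite{WX} reduced it to a power of $\log N$. We know of no earlier uniform bound with $p>2$ for waves when $d\ge2$, or for eigenfunctions when $d\ge3$.

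\subsubsection{Earlier Ideas Used in the Proof}
The decomposition into pairs is a Whitney decomposition as in \cite{TVV}, and Lemma~\ref{lem:orth} is a weighted form of the orthogonality behind the high-low method \cite{GMW}. For $d=1$, telescoping sums of masses and the absorption of a best constant appear, in a $3$-adic setting, in \cite{DFGGL}. Lemma~\ref{lem:rev} is related to Stein's $L\log L$ theorem \cite{St}. Lemmas~\ref{lem:ratio} and~\ref{lem:over} quantify the principle of De Philippis and Rindler \cite{DR} that Fourier constraints restrict the concentration of measures. Sorting concentration by direction is suggested by the structure theory of null sets \cite{ACP} and by the martingale approach to it announced by Cs\"ornyei and Jones. In \S\ref{sec:obs}, we combine the induction on sublattices of \cite{AM,BZ} with the method of limit operators (see \cite{LS}) and the uniqueness-compactness argument of \cite{BLR}. The use of Hardy spaces in time comes from \cite{BZ}.

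\subsection{Paper Organization and Notations}

In \S\ref{sec:LP} we collect weighted estimates. Theorems~\ref{thm:str} and~\ref{thm:obs} are proved in \S\ref{sec:str} and \S\ref{sec:obs}.

We write $D=-i\nabla$, and regard functions on $\T$ as periodic functions on $\R^d$ in convolutions. A \emph{wave} is a finite sum $\sum_{\xi\in\Gamma}c_\xi e^{i(\xi\cdot x-t|\xi|^2)}$; its \emph{frequencies} are the $\xi$ with $c_\xi\ne0$. In \S\ref{sec:LP} and \S\ref{sec:str},
\[
0<\ep\le1/2,\qquad q=1+\ep,
\]
and the constants in $\lesssim$ and $\asymp$ depend only on $d$ and on fixed cutoff functions. In particular, they do not depend on $\ep$. In these two sections, integrals with no indicated measure and the norms $\|\cdot\|_s$ refer to the probability measure
\[
\mathrm{d}\nu=\frac{\mathrm{d}t\dd x}{\pi(1+t^2)}\quad\text{on }\R\times\T.
\]

\section{Weighted Littlewood--Paley Estimates}\label{sec:LP}

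By time translation and the conservation of the $L^2$ norm, it suffices to prove Theorem~\ref{thm:str} for one interval. By parabolic scaling, we may thus assume that $|k|\ge40$ for all $k\in\Gamma\setminus\{0\}$.

\subsection{Sectors}

Let $\cZ=d^{-1/2}\mathbb{Z}^d$. Fix a smooth $\phi\ge0$, supported in the unit ball, with $\sum_{a\in\cZ}\phi(\cdot-a)=1$. Fix a smooth $\psi$, supported in $\{20\le|k|\le80\}$, with $\sum_{n\in\mathbb Z}\psi(2^{-n}k)=1$ for $k\ne0$.

A \emph{sector} is a pair $(h,\lambda_0)$ with $h\in\cZ$, $19\le|h|\le81$, and $\lambda_0\in\{1,2,4,\dots,64\}$. Given a sector, set
\[
\psi_h=\psi\,\phi(\cdot-h),\qquad\lambda_j=128^j\lambda_0,\qquad Q_j=\psi_h(D_x/\lambda_j),\qquad j\ge0.
\]
The number of sectors depends only on $d$, and for trigonometric polynomials,
\begin{equation}\label{eq:LP}
f=\int_\T f\dd x+\sum_{\text{sectors}}\sum_{j\ge0}Q_jf.
\end{equation}
If $|k-h|\le1$, then $|h|-2\le k\cdot h/|k|\le|h|$. Hence
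\begin{equation}\label{eq:ell}
14\le\frac{k}{|k|}\cdot h'\le84\qquad\text{if }|k-h|\le1\text{ and }|h'-h|\le3.
\end{equation}
The ellipticity of $\Delta$ enters through this inequality.

\subsection{Poisson Averages}

The Poisson semigroup $\cP_y=e^{-y|D_x|}$ has kernel $K_y(x)=c_dy(y^2+|x|^2)^{-(d+1)/2}$, which satisfies
\begin{equation}\label{eq:harn}
(y/y')K_{y'}\le K_y\le(y'/y)^dK_{y'},\qquad0<y\le y'.
\end{equation}
Put $P_j=\cP_{1/\lambda_j}$ and $R_j=\cP_{1/\lambda_j-1/\lambda_{j+1}}$, so that $P_j=R_jP_{j+1}$.

A \emph{weight} is a bounded continuous $\sigma\ge0$ on $\R\times\T$ with $\int_\T\sigma(t,x)\dd x>0$ for all $t$. The \emph{energy} of $f$ in a sector, relative to $\sigma$, is
\[
E(f;\sigma)=\sum_{j\ge0}\int|Q_jf|^2(P_j\sigma)^{\ep-1}.
\]
For $0\le s\le1$, the function $(f,\sigma)\mapsto|f|^2\sigma^{-s}$ is convex on $\mathbb C\times(0,\infty)$, because $|f|^2/v$ is convex and decreasing in $v$, and $\sigma^s$ is concave. Thus $E$ is jointly convex. It is also decreasing in $\sigma$ and jointly homogeneous of degree $q$. For $\sigma>0$, Jensen's inequality gives
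\begin{equation}\label{eq:jen}
\int|\cP_yf|^2(\cP_y\sigma)^{-s}\le\int|f|^2\sigma^{-s}.
\end{equation}
Since $P_jP_j\sigma\asymp P_j\sigma$, any convolution $T$ in $x$ whose kernel is $O(K_{1/\lambda_j})$, such as $Q_j$, satisfies
\begin{equation}\label{eq:wt}
\int|Tf|^2(P_j\sigma)^{-s}\lesssim\int|f|^2(P_j\sigma)^{-s}.
\end{equation}

We also need averages in space-time. Given $\lambda\ge1$ and $\xi_0\in\R^d$, the associated \emph{moving frame} is $(t',x')=(\lambda t,x-2t\xi_0)$. Let $\widetilde\cP_y=e^{-y|D_{t',x'}|}$ be the Poisson semigroup of $\R^{1+d}$ in this frame, and define $\widetilde P_j,\widetilde R_j$ as above. The $t$-marginal of its kernel is the one-dimensional Poisson kernel at height $y/\lambda$, and the density of $\nu$ is that kernel at height $1$. By the semigroup property and \eqref{eq:harn},
\begin{equation}\label{eq:time}
\int\widetilde\cP_yf\le(1+y)\int f,\qquad f\ge0.
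\end{equation}

\begin{lemma}\label{lem:loc}
Let $v$ be a wave and $\lambda\ge1$.
\begin{enumerate}
\item There holds $\sum_{a\in\cZ}|\phi(D_x/\lambda-a)v|^2\lesssim\cP_{1/\lambda}|v|^2$.
\item If the frequencies of $v$ satisfy $|\xi-\xi_0|\le100\lambda$, then $\widetilde\cP_y|v|^2\asymp\cP_y|v|^2$ for all $y\ge1/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is classical (see \cite{RdF}). Rescale to $\lambda=1$. Up to a constant, the numbers $\phi(D_x-a)v(t,x)$ are the Fourier coefficients of the periodization of $z\mapsto\check\phi(z)v(t,x-z)$ along the lattice dual to $\cZ$. By Parseval and Cauchy--Schwarz, the sum of their squares is $\lesssim\int_{\R^d}|\check\phi(z)||v(t,x-z)|^2\dd z$.

For the second, translate the point of evaluation to the origin of the moving frame. There $|v|=|w|$, where $w(t')=e^{-it'\lambda\Phi(D_{x'}/\lambda)}w(0)$ and $\Phi\in C_c^\infty$ is real and equals $|\xi|^2$ for $|\xi|\le100$. With $Y=y+|t'|$, the derivatives of order $n$ of this symbol are $O_n(Y^n)$. Hence the multiplier and its inverse are uniformly bounded on $L^2(\R^d,(Y+|x'|)^{-d-2}\dd x')$. Indeed, after a dilation and a Fourier transform, this says that functions with bounded derivatives multiply $H^{-(d+2)/2}$. Therefore
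\[
\widetilde\cP_y|v|^2(0)\asymp\iint\frac{y|w(t',x')|^2\dd x'\dd t'}{(y+|t'|+|x'|)^{d+2}}
\asymp\iint\frac{y|w(0,x')|^2\dd x'\dd t'}{(y+|t'|+|x'|)^{d+2}}\asymp\cP_y|v|^2(0).\qedhere
\]
\end{proof}

\subsection{Ratios of Averages}

The next two lemmas express that the ratio of two averages varies little from one scale to the next. Their constants stay bounded as $\ep\to0$.

\begin{lemma}\label{lem:tel}
Let $\sigma$ be a weight. Suppose that, for all $j\ge0$,
\[
P_j\sigma\le H_j\le2P_j\sigma,\qquad R_jH_{j+1}=H_j+\gamma_j,\qquad\gamma_j\ge0.
\]
Then $\sum_j\int(P_j\sigma)^\ep\gamma_j\lesssim\int\sigma^q$. The same holds for $\widetilde P_j,\widetilde R_j$, uniformly in the frame.
\end{lemma}

\begin{proof}
By Jensen's inequality, $R_j(H_{j+1}^q)\ge(H_j+\gamma_j)^q\ge H_j^q+(P_j\sigma)^\ep\gamma_j$. Integrating, and using \eqref{eq:time} in the space-time case, we get
\[
\int(P_j\sigma)^\ep\gamma_j\le(1+\lambda_j^{-1})\int H_{j+1}^q-\int H_j^q,\qquad\int H_j^q\lesssim\int\sigma^q.
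\]
Sum over $j$ and use $\sum_j\lambda_j^{-1}\le2$.
\end{proof}

\begin{lemma}\label{lem:ratio}
If $\sigma$ is a weight and $0\le f\le\sigma$, then
\[
\sum_{j\ge0}\int\Bigl|Q_jf-\frac{P_jf}{P_j\sigma}Q_j\sigma\Bigr|^2(P_j\sigma)^{\ep-1}\lesssim\int\sigma^q.
\]
The same holds with $P_j$ replaced by $\widetilde P_j$ and $Q_j$ by $\Psi(D_{t',x'}/\lambda_j)$, for any fixed $\Psi\in C_c^\infty(\R^{1+d}\setminus\{0\})$.
\end{lemma}

\begin{proof}
Both cases have the same proof. Write $Q_j=T_jP_{j+1}$. The symbol of $T_j$ is a fixed test function dilated by $\lambda_j$, so its kernel is bounded by a constant times that of $R_j$. Set $\sigma_j=P_j\sigma$ and $r_j=P_jf/\sigma_j$. At a point $z$, the expression to be estimated equals $T_j[(r_{j+1}-r_j(z))\sigma_{j+1}](z)$. By Cauchy--Schwarz, its squared modulus is $\lesssim\sigma_j(z)\gamma_j(z)$, where
\[
\gamma_j(z)=R_j[(r_{j+1}-r_j(z))^2\sigma_{j+1}](z)=\bigl(R_j(r_{j+1}^2\sigma_{j+1})-r_j^2\sigma_j\bigr)(z).
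\]
Apply Lemma~\ref{lem:tel} with $H_j=(1+r_j^2)\sigma_j$.
\end{proof}

\subsection{A Reverse Inequality}

For nonnegative functions, the energy controls the $L^q$ norm with a small constant.

\begin{lemma}\label{lem:rev}
Let $\rho$ and $W$ be weights which are trigonometric polynomials in $x$. Assume that $W\ge1+\rho$ and that $\int_\T\rho(t,x)\dd x=1$ for all $t$. Then
\[
\int\rho^q\le\|W\|_q^\ep+C_d\Bigl(\ep\,\|W\|_q^q\sum_{\text{\rm sectors}}E(\rho;W)\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
The functions $\rho_y=\cP_y\rho$ and $W_y=\cP_yW$ are harmonic in $(x,y)$. Write $\nabla=\nabla_{x,y}$ and
\[
\mathcal G(f)=\int_0^\infty\Bigl(\int|y\nabla\cP_yf|^2W_y^{\ep-1}\Bigr)\frac{\mathrm{d}y}{y}.
\]
For fixed $t$, the function $F(y)=\int_\T\rho_yW_y^\ep\dd x$ satisfies $F(0)-F(\infty)=\int_0^\infty yF''\dd y$ and
\[
F''=\int_\T\Bigl(2\ep W_y^{\ep-1}\nabla\rho_y\cdot\nabla W_y-\ep(1-\ep)\rho_yW_y^{\ep-2}|\nabla W_y|^2\Bigr)\dd x.
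\]
Discard the last term and integrate in $t$. As $F(\infty)=(\int_\T W\dd x)^\ep$, this gives
\[
\int\rho^q\le\int\rho W^\ep\le\|W\|_q^\ep+2\ep\,\mathcal G(\rho)^{1/2}\mathcal G(W)^{1/2}.
\]
The same identity with $W$ in place of $\rho$ gives $\ep q\,\mathcal G(W)\le\|W\|_q^q$. It remains to bound $\mathcal G(\rho)$ by the sum of the energies.

Fix a sector, let $e_j$ be the $j$-th term of $E(\rho;W)$, and put $v=y\lambda_j$. On functions with frequencies $|k|\asymp\lambda_j$, the operator $y\nabla\cP_y$ acts as a convolution with kernel $O(v(1+v)^{-d-2}K_{1/\lambda_j})$. By \eqref{eq:harn}, $W_y\ge\min(v,v^{-d})P_jW$. Thus \eqref{eq:wt} yields
\[
\int|y\nabla\cP_yQ_j\rho|^2W_y^{\ep-1}\lesssim\min(v,v^{-1})\,e_j.
\]
By \eqref{eq:LP} and the inequalities of Minkowski and Cauchy--Schwarz,
\[
\mathcal G(\rho)\lesssim\sum_{\text{sectors}}\int_0^\infty\Bigl(\sum_j\min\bigl(y\lambda_j,(y\lambda_j)^{-1}\bigr)^{1/2}e_j^{1/2}\Bigr)^2\frac{\mathrm{d}y}y\lesssim\sum_{\text{sectors}}\sum_je_j.\qedhere
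\]
\end{proof}

\section{Strichartz Estimates for the Free Propagator}\label{sec:str}

In this section, we prove Theorem~\ref{thm:str}. Fix a nonempty finite set $S\subset\Gamma$, and let $A\in[1,\infty)$ be the least constant such that
\begin{equation}\label{eq:A}
\int|v|^{2q}\le A\|v\|_2^{2q}
\end{equation}
for all waves with frequencies in $S$. We must bound $A$ independently of $S$ for some $\ep=\ep_d$.

Let $u$ be such a wave, with coefficients $c_\xi$ and $\|u\|_2=1$. Set $\rho=|u|^2$ and $\mu(\xi)=|c_\xi|^2$, so that $\sum\mu(\xi)=1$. The theorem follows from an estimate in each sector.

\begin{proposition}\label{prop:main}
For each sector there exists a weight $W\ge1+\rho$, which is a trigonometric polynomial in $x$, such that
\[
\|W\|_q\le3A^{1/q},\qquad E(\rho;W)\lesssim\frac{A}{\ep|\log\ep|}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:str}]
Apply Lemma~\ref{lem:rev} to the sum of these weights over all sectors, recalling that $E$ decreases with the weight. Taking the supremum over $u$, we find
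\[
A\le C_dA^{\ep/q}+C_d|\log\ep|^{-1/2}A.
\]
Choose $\ep$ so that the last term is at most $A/2$. Then $A^{1/q}\le2C_d$, and the theorem follows by density with $p_d=2q$.
\end{proof}

For the rest of this section, the sector $(h,\lambda_0)$ is fixed.

\subsection{Pairs and Their Masses}

For $j\ge0$ and $a\in\cZ$, define
\[
\phi_a(\xi)=\phi(\xi/\lambda_j-a),\qquad u_a=\phi_a(D_x)u,\qquad\mu_a=\sum_\xi\phi_a(\xi)\mu(\xi),
\]
where the level $j$ is omitted from the notation. By \eqref{eq:A},
\begin{equation}\label{eq:piece}
\||u_a|^2\|_q\le A^{1/q}\mu_a.
\end{equation}
A \emph{pair} of level $j$ is a triple $\alpha=(j,a,b)$ with $|a-b-h|\le3$ and $\mu_a\mu_b>0$. Its \emph{center} is $\lambda_j(a+b)/2$. There are finitely many pairs; let $J\ge0$ bound their levels. Considering Fourier supports, we have
\begin{equation}\label{eq:pairs}
Q_j\rho=Q_j\sum_{\alpha\text{ of level }j}u_a\overline{u_b}.
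\end{equation}
Let $\mu_\alpha^+$ and $\mu_\alpha^-$ be the larger and the smaller of $\mu_a,\mu_b$, and let $\kappa_\alpha=\mu_\alpha^-/\mu_\alpha^+$. An affine hyperplane is \emph{admissible} if it has a normal vector $k$ with $|k-h|\le1$.

\begin{lemma}\label{lem:mass}
There exist numbers $w_\alpha>0$ with the following properties.
\begin{enumerate}
\item For every $j$ and every admissible hyperplane $H$, the sum of $w_\alpha$ over the pairs of level $j$ whose center is within $3\lambda_j$ of $H$ is $\lesssim1$.
\item With $\beta_\alpha=\mu_\alpha^+/w_\alpha$, and uniformly for $0<s\le1$, the sum over the pairs of all levels satisfies
\[
\sum_\alpha\mu_\alpha^-\beta_\alpha^s\,(1+s-\kappa_\alpha^s)\lesssim1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a\sim b$ if $|a-b-h|\le3$ or $|b-a-h|\le3$. Every $a\in\cZ$ has the same number $n\lesssim1$ of neighbors. On the support of $\mu$, define $g_{J+1}=1$ and, for $j=J,\dots,0$,
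\[
w_a=\sum_\xi\phi_ag_{j+1}\mu,\qquad
g_j=\sum_{a:\,\mu_a>0}\ \sum_{b\sim a}\frac{\phi_a}{n}\Bigl(g_{j+1}+\frac{w_b}{\mu_a}\Bigr).
\]
The coefficients $\phi_a/n$ in the double sum add up to $1$. Set $w_\alpha=w_a+w_b$.

Let $H$ be admissible and $N_j=\{\xi:\dist(\xi,H)\le\lambda_j\}$. If the support of $\phi_a$ meets $N_j$ and $b\sim a$, then by \eqref{eq:ell} every point of the support of $\phi_b$ is at distance between $11\lambda_j$ and $87\lambda_j$ from $H$. This support is thus contained in $N_{j+1}\setminus N_j$. Each $b$ arises from at most $n$ indices $a$, so
\[
\sum_{N_j}g_j\mu\le\sum_{N_j}g_{j+1}\mu+\sum_{N_{j+1}\setminus N_j}g_{j+1}\mu=\sum_{N_{j+1}}g_{j+1}\mu.
\]
By induction, all these sums are at most $1$. For the pairs in the first assertion, $\phi_a$ and $\phi_b$ are supported in $N_{j+1}$. Hence $\sum w_\alpha\le n\sum_{N_{j+1}}g_{j+1}\mu\le n$.

For the second assertion, let $\Phi_j=\sum_\xi g_j^{-s}\mu\in[0,1]$. The functions $g\mapsto g^{-s}$ and $g\mapsto g^{-s}-(g+c)^{-s}$, where $c\ge0$, are convex. Two applications of Jensen's inequality give
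\begin{align*}
n(\Phi_{j+1}-\Phi_j)&\ge\sum_{a:\,\mu_a>0}\sum_{b\sim a}\sum_\xi\phi_a\mu\,\bigl(g_{j+1}^{-s}-(g_{j+1}+w_b/\mu_a)^{-s}\bigr)\\
&\ge\sum_{a:\,\mu_a>0}\sum_{b\sim a}\mu_a^{1+s}\bigl(w_a^{-s}-(w_a+w_b)^{-s}\bigr).
\end{align*}
Each pair $\alpha$ of level $j$ accounts for two terms of the last sum. Suppose by symmetry that $\mu_b\le\mu_a$, and put $x=w_b/w_\alpha\in(0,1)$. These two terms add up to
\[
\mu_\alpha^-\beta_\alpha^s\Bigl(\frac{(1-x)^{-s}-1}{\kappa_\alpha}+\kappa_\alpha^s(x^{-s}-1)\Bigr)
\ge\mu_\alpha^-\beta_\alpha^s\Bigl(s\frac{x}{\kappa_\alpha}+\Bigl(\frac{x}{\kappa_\alpha}\Bigr)^{-s}-\kappa_\alpha^s\Bigr).
\]
Since $sy+y^{-s}\ge1+s$ for all $y>0$, we conclude by summing over $j$.
\end{proof}

Let $\delta=\ep^{1/12}$. Call a pair \emph{principal} if $\kappa_\alpha\ge\delta$ and $\beta_\alpha^\ep\ge\delta$, and \emph{minor} otherwise. Writing $\mu_\alpha=\mu_a+\mu_b$, we claim that
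\begin{equation}\label{eq:count}
Z:=\sum_{\text{principal}}\mu_\alpha\lesssim\ep^{-7/6},\qquad
\sum_{\text{minor}}\mu_\alpha^-\beta_\alpha^\ep\lesssim\frac1{\ep|\log\ep|}.
\end{equation}
Indeed, the lemma gives $\sum_\alpha\mu_\alpha^-\beta_\alpha^s\lesssim1/s$, and principal pairs satisfy $\mu_\alpha\le2\delta^{-2}\mu_\alpha^-\beta_\alpha^\ep$. This proves the first bound. The pairs with $\beta_\alpha^\ep<\delta$ contribute at most $\delta^{1/2}\sum\mu_\alpha^-\beta_\alpha^{\ep/2}\lesssim\delta^{1/2}/\ep$ to the second sum. For those with $\kappa_\alpha<\delta$, use the lemma with $s=\ep$, together with $1-\kappa_\alpha^\ep\ge1-\delta^\ep\gtrsim\ep|\log\ep|$.

\subsection{Weighted Orthogonality}

The following estimate handles the minor pairs.

\begin{lemma}\label{lem:orth}
For any family $\mathcal F$ of pairs of level $j$,
\[
\int\Bigl|Q_j\sum_{\alpha\in\mathcal F}u_a\overline{u_b}\Bigr|^2(P_j\rho)^{\ep-1}\lesssim A\sum_{\alpha\in\mathcal F}\mu_\alpha^-\beta_\alpha^\ep.
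\]
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_j$. Write $u_a\overline{u_b}=v_\alpha^+v_\alpha^-$, where $v_\alpha^\pm\in\{u_a,\overline{u_b}\}$ is the factor corresponding to $\mu_\alpha^\pm$. We freeze the factors $v_\alpha^+$ and interpolate in the others.

Fix a smooth $\chi(\tau,\xi)$ which equals $1$ for $|\tau|,|\xi|\le1$ and is supported in $\{|\tau|,|\xi|\le2\}$. For $c\in\cZ$, let $L_c$ be the space-time multiplier with symbol
\[
\chi\bigl(\lambda^{-2}(\tau+2\lambda c\cdot\xi-\lambda^2|c|^2),\ \lambda^{-1}\xi-c\bigr).
\]
Then $L_cu_c=u_c$, and $|\xi-\lambda c|\le2\lambda$ and $|\tau+|\xi|^2|\le6\lambda^2$ on the support of the symbol. Set $L_\alpha=L_a$ if $v_\alpha^-$ is the factor $u_a$, and $L_\alpha f=\overline{L_b\bar f}$ otherwise.

Let $|L_\alpha|$ denote convolution with the modulus of the kernel of $L_\alpha$. This modulus is $\lambda^{d+2}|\check\chi(\lambda^2t,\lambda(x-2t\lambda c))|$, with $c=a$ or $c=b$. Since $\lambda\ge1$, the operator $|L_\alpha|$ is bounded on $L^1(\nu)$ and $L^\infty(\nu)$. Hence it and its $\nu$-adjoint $|L_\alpha|^*$ are uniformly bounded on all $L^s(\nu)$. By \eqref{eq:piece}, the function $B_\alpha=|L_\alpha|^*(|v_\alpha^+|^2)$ satisfies $\|B_\alpha\|_q\lesssim A^{1/q}\mu_\alpha^+$.

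For a family $f=(f_\alpha)_{\alpha\in\mathcal F}$ of bounded functions, put $Tf=\sum_\alpha Q_j(v_\alpha^+L_\alpha f_\alpha)$. By Lemma~\ref{lem:loc}, $\sum_\alpha|v_\alpha^+|^2\lesssim P_j\rho$. Thus \eqref{eq:wt} and Cauchy--Schwarz give
\begin{equation}\label{eq:e0}
\int|Tf|^2(P_j\rho)^{-1}\lesssim\sum_\alpha\int|f_\alpha|^2.
\end{equation}

For the other endpoint, we use the function
\begin{equation}\label{eq:eta}
\eta(t)=\int_0^1e^{(it-1)\tau}\dd\tau=\frac{1-e^{it-1}}{1-it},
\end{equation}
which has spectrum in $[0,1]$ and satisfies $|\eta(t)|^2\asymp(1+t^2)^{-1}$. Let $(\tau,k)$ belong to the spectrum of $\eta Q_j(v_\alpha^+L_\alpha f_\alpha)$. Then $|k-\lambda h|\le\lambda$, and $k=\xi-\xi'$ with
\[
|\xi-\lambda a|\le2\lambda,\qquad|\xi'-\lambda b|\le2\lambda,\qquad|\tau+k\cdot(\xi+\xi')|\le7\lambda^2.
\]
As $|k|\ge18\lambda$, the center of $\alpha$ is within $3\lambda$ of the admissible hyperplane $\{\zeta:2k\cdot\zeta=-\tau\}$. By Lemma~\ref{lem:mass}, the pairs contributing to a given $(\tau,k)$ therefore satisfy $\sum w_\alpha\lesssim1$. Plancherel's theorem on $\R\times\T$ and Cauchy--Schwarz yield
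\begin{equation}\label{eq:e1}
\int|Tf|^2\lesssim\sum_\alpha\frac1{w_\alpha}\int|v_\alpha^+|^2|L_\alpha f_\alpha|^2\lesssim\sum_\alpha\int|f_\alpha|^2\frac{B_\alpha}{w_\alpha},
\end{equation}
where we used $|L_\alpha f_\alpha|^2\lesssim|L_\alpha|(|f_\alpha|^2)$.

By the theorem of Stein and Weiss \cite{SW}, two weighted $L^2$ bounds for a linear operator imply the bound in which the weights and the constants are replaced by their geometric means with exponents $1-\ep$ and $\ep$. From \eqref{eq:e0} and \eqref{eq:e1} we get
\[
\int|Tf|^2(P_j\rho)^{\ep-1}\lesssim\sum_\alpha\int|f_\alpha|^2\Bigl(\frac{B_\alpha}{w_\alpha}\Bigr)^\ep\le\sum_\alpha\||f_\alpha|^2\|_q\Bigl(\frac{\|B_\alpha\|_q}{w_\alpha}\Bigr)^\ep.
\]
Take $f_\alpha=v_\alpha^-$ and use \eqref{eq:piece}.
\end{proof}

\subsection{Energy of an Overlap}

For a pair $\alpha=(i,a,b)$, define its density and its \emph{overlap} by
\[
\sigma_\alpha=|u_a|^2+|u_b|^2,\qquad m_\alpha=\min(|u_a|^2,|u_b|^2).
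\]

\begin{lemma}\label{lem:over}
If $\alpha$ has level $i$, then $E(P_im_\alpha;P_i\sigma_\alpha)\lesssim\int\sigma_\alpha^q\le A\mu_\alpha^q$.
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{eq:piece}. We drop the index $\alpha$. For $j>i$, the factor $e^{-|k|/\lambda_i}$ in the symbol shows that the kernel of $Q_jP_i$ is $O((\lambda_i/\lambda_j)^{d+1}K_{1/\lambda_j})$. By \eqref{eq:harn}, $|Q_jP_im|\lesssim(\lambda_i/\lambda_j)P_i\sigma$ and $P_jP_i\sigma\asymp P_i\sigma$. These levels thus contribute $\lesssim\int(P_i\sigma)^q\le\int\sigma^q$.

For $j\le i$, we remove $P_i$ by \eqref{eq:jen}, and apply Lemma~\ref{lem:ratio} with $f=m$. It remains to prove
\begin{equation}\label{eq:rem}
\sum_{j\le i}\int\Bigl|\frac{P_jm}{P_j\sigma}Q_j\sigma\Bigr|^2(P_j\sigma)^{\ep-1}\lesssim\int\sigma^q.
\end{equation}

Use the moving frame with $\lambda=\lambda_i$ and $\xi_0=\lambda_ib$. In this frame, for $c\in\{a,b\}$, the space-time frequencies $(\tau,k)$ of $|u_c|^2$ have the form
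\[
k=\xi-\xi',\qquad\tau=-k\cdot(\xi+\xi'-2\xi_0)/\lambda_i,\qquad|\xi-\lambda_ic|,\,|\xi'-\lambda_ic|\le\lambda_i.
\]
Suppose that $\psi_h(k/\lambda_j)\ne0$. Then $\tau/|k|\in[-2,2]$ if $c=b$, whereas $\tau/|k|\in[-170,-26]$ if $c=a$, by \eqref{eq:ell}. Choose $\chi_c\in C_c^\infty(\R)$ equal to $1$ on the interval corresponding to $c$ and to $0$ on the other. Let $\Psi_c(\tau,k)=\psi_h(k)\chi_c(\tau/|k|)$ and $Q_j^c=\Psi_c(D_{t',x'}/\lambda_j)$. Then
\[
Q_j\sigma=Q_j^a\sigma+Q_j^b\sigma,\qquad Q_j^a|u_b|^2=0,\qquad Q_j^b|u_a|^2=0.
\]
The space-time case of Lemma~\ref{lem:ratio}, applied to $Q_j^a$ and $f=|u_b|^2$, therefore gives
\[
\sum_{j\le i}\int\Bigl|\frac{\widetilde P_j|u_b|^2}{\widetilde P_j\sigma}Q_j^a\sigma\Bigr|^2(\widetilde P_j\sigma)^{\ep-1}\lesssim\int\sigma^q,
\]
and likewise with $a$ and $b$ exchanged. Since $j\le i$, Lemma~\ref{lem:loc} allows us to replace $\widetilde P_j$ by $P_j$ in both bounds. As $m\le|u_a|^2$ and $m\le|u_b|^2$, they imply \eqref{eq:rem}.
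\end{proof}

\subsection{Energy in a Sector}

We now combine the estimates for the two kinds of pairs.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Split \eqref{eq:pairs} as $Q_j\rho=F_j+F_j'$, where $F_j$ contains the principal pairs and $F_j'$ the minor ones. By Lemma~\ref{lem:orth} and \eqref{eq:count}, for any weight $W\ge\rho$,
\begin{equation}\label{eq:minor}
\sum_j\int|F_j'|^2(P_jW)^{\ep-1}\lesssim\frac A{\ep|\log\ep|}.
\end{equation}
If there are no principal pairs, take $W=1+\rho$. Otherwise, let $\mathcal F_j$ be the set of principal pairs of level $j$, and define
\[
W=1+\rho+\frac1Z\sum_j\sum_{\alpha\in\mathcal F_j}P_j\sigma_\alpha,\qquad
M_j=\frac1Z\sum_{\alpha\in\mathcal F_j}P_jm_\alpha,\qquad M=\sum_jM_j.
\]
Then $0\le M\le W$, and $\|W\|_q\le3A^{1/q}$ by \eqref{eq:piece}. The monotonicity, convexity and homogeneity of $E$, together with Lemma~\ref{lem:over}, give
\begin{equation}\label{eq:EM}
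E(M;W)\le\sum_j\sum_{\alpha\in\mathcal F_j}\frac{\mu_\alpha}Z\,\mu_\alpha^{-q}E(P_jm_\alpha;P_j\sigma_\alpha)\lesssim A.
\end{equation}
Put $W_j=P_jW$, $\vartheta=\ep^{1/3}$ and $X_j=\{P_jM\le\vartheta W_j\}\subset\R\times\T$.

\smallskip
\emph{The region of large overlap.} Let $\Theta_jf=Q_jf-(P_jf/W_j)Q_jW$. Outside $X_j$,
\[
|Q_j\rho|\le|\Theta_j\rho|+|Q_jW|\le|\Theta_j\rho|+\vartheta^{-1}\bigl(|Q_jM|+|\Theta_jM|\bigr).
\]
By Lemma~\ref{lem:ratio} and \eqref{eq:EM},
\begin{equation}\label{eq:large}
\sum_j\int_{X_j^c}|Q_j\rho|^2W_j^{\ep-1}\lesssim\vartheta^{-2}A=\ep^{-2/3}A.
\end{equation}

\emph{The region of small overlap.} We have $|u_au_b|^2\le m_\alpha\sigma_\alpha$, and $\sum_{\mathcal F_j}\sigma_\alpha\lesssim P_j\rho$ by Lemma~\ref{lem:loc}. By Cauchy--Schwarz,
\begin{equation}\label{eq:F}
|F_j|^2\lesssim\Bigl(P_j\sum_{\mathcal F_j}m_\alpha\Bigr)\Bigl(P_j\sum_{\mathcal F_j}\sigma_\alpha\Bigr)\lesssim ZM_jW_j.
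\end{equation}
Define $Y_j=0$ for $j>J$, and $Y_j=R_jY_{j+1}+M_j\one_{X_j}$ for $j\le J$. By descending induction and \eqref{eq:harn},
\[
0\le Y_j\le\frac1Z\sum_{i\ge j}\sum_{\alpha\in\mathcal F_i}P_jm_\alpha\le2^dP_jM.
\]
We deduce that $Y_j\le2^d\vartheta W_j$ everywhere. On $X_j$, this follows from the last display. Outside $X_j$, it follows by descending induction, since there $Y_j=R_jY_{j+1}$, while $R_jW_{j+1}=W_j$. Hence Lemma~\ref{lem:tel} applies with
\[
\sigma=W,\qquad H_j=2W_j-\frac{Y_j}{2^d\vartheta},\qquad\gamma_j=\frac{M_j\one_{X_j}}{2^d\vartheta}.
\]
Together with \eqref{eq:F} and \eqref{eq:count}, it gives
\begin{equation}\label{eq:small}
\sum_j\int_{X_j}|F_j|^2W_j^{\ep-1}\lesssim Z\sum_j\int_{X_j}W_j^\ep M_j\lesssim Z\vartheta A\lesssim\ep^{-5/6}A.
\end{equation}
The proposition follows from \eqref{eq:minor}, \eqref{eq:large} and \eqref{eq:small}.
\end{proof}

\section{Observability for General Propagators}\label{sec:obs}

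In this section, we prove Theorem~\ref{thm:obs}. The torus is again arbitrary, time carries the Lebesgue measure, and $p=p_d$, $r=r_d$. Choose $I=[-T,T]$ such that $\Omega\cap(I\times\T)$ has positive measure, and let $b$ be the indicator of this set.

For $\theta\in\R^d$, let $\cH_{V,\theta}=-\Delta+2\theta\cdot D+V$. Since $r>\max(2,d)$, this operator is self-adjoint on $H^2(\T)$, is bounded below, and has compact resolvent. Denote its propagator by $\cU_{V,\theta}$, and define the Gramian
\[
G(V,b,\theta)=\int_I\cU_{V,\theta}(t)^*\,b(t,\cdot)\,\cU_{V,\theta}(t)\dd t.
\]
A subgroup $\Lambda\subset\Gamma$ is \emph{primitive} if $\Lambda=\Gamma\cap\lsp\Lambda$. Let $f_\Lambda$ denote the projection of $f$ onto the spatial frequencies in $\Lambda$. Being an average of translations, this projection preserves nonnegativity and integrals, and contracts all Lebesgue norms. Set $G_{\Lambda,\theta}=G(V_\Lambda,b_\Lambda,\theta)$, so that $0\le G_{\Lambda,\theta}\le2T$. Theorem~\ref{thm:obs} is the case $(\Lambda,\theta)=(\Gamma,0)$ of the following statement.

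\begin{theorem}\label{thm:gram}
There exists $c>0$ such that $G_{\Lambda,\theta}\ge c$ on $L^2(\T)$ for all primitive $\Lambda$ and all $\theta\in\R^d$.
\end{theorem}

\subsection{Perturbation Estimates}

We first extend Theorem~\ref{thm:str} to equations with potentials.

\begin{lemma}\label{lem:pert}
For real $V,V'$ in a bounded subset of $L^r(\T)$, and uniformly in $\theta$,
\[
\|\cU_{V,\theta}f\|_{L^p(I\times\T)}\le C\|f\|_{L^2},\qquad
\sup_{t\in I}\|\cU_{V,\theta}(t)-\cU_{V',\theta}(t)\|\le C\|V-V'\|_{L^r}.
\]
Consequently, for bounded $b'$,
\begin{equation}\label{eq:cont}
\|G(V_\Lambda,b_\Lambda,\theta)-G(V'_\Lambda,b'_\Lambda,\theta)\|\le C\bigl(\|V-V'\|_{L^r}+\|b-b'\|_{L^{r/2}(I\times\T)}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Since $\cU_{0,\theta}(t)f(x)=e^{it\Delta}f(x-2t\theta)$, Theorem~\ref{thm:str} holds uniformly in $\theta$. Let $f\in H^2$ and $u=\cU_{V,\theta}f$. On an interval $I'\subset I$, Duhamel's formula and Minkowski's inequality give
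\[
\|u\|_{L^p(I'\times\T)}\le C\|f\|_{L^2}+C\|Vu\|_{L^1(I';L^2)}<\infty.
\]
The last norm is at most $|I'|^{1-1/p}\|V\|_{L^r}\|u\|_{L^p(I'\times\T)}$, so it can be absorbed when $I'$ is short. Subdivision and density give the first estimate. The second follows from Duhamel's formula and the resulting bound on $\|(V-V')u\|_{L^1(I;L^2)}$. To get \eqref{eq:cont}, first replace $V$ by $V'$ using $0\le b_\Lambda\le1$. Then replace $b$ by $b'$ using H\"older's inequality.
\end{proof}

\subsection{Limits of Gramians}

We regard operators as matrices in the basis $(e^{i\xi\cdot x})_{\xi\in\Gamma}$. A matrix has \emph{width} at most $N$ if its entries vanish for $|\xi-\xi'|>N$.

The matrix $G_{\Lambda,\theta}$ is block diagonal with respect to the cosets of $\Lambda$. It depends on $\theta$ only through the orthogonal projection $\proj_\Lambda\theta$ on $\lsp\Lambda$, since translations orthogonal to $\Lambda$ commute with $V_\Lambda$ and $b_\Lambda$. Moreover,
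\begin{equation}\label{eq:gal}
e^{-i\xi\cdot x}G_{\Lambda,\theta}\,e^{i\xi\cdot x}=G_{\Lambda,\theta+\xi},\qquad\xi\in\Gamma.
\end{equation}

\begin{lemma}\label{lem:lim}
The following statements hold.
\begin{enumerate}
\item For every $\delta>0$ there exists $N$ such that each $G_{\Lambda,\theta}$ is within $\delta$, in operator norm, of a matrix of width at most $N$.
\item Let $\Lambda_n$ be primitive of rank $\ell$, and let $\theta_n\in\lsp\Lambda_n$. Along a subsequence, $G_{\Lambda_n,\theta_n}$ converges strongly to some $G_{\Lambda,\theta}$, where either $\Lambda$ has rank less than $\ell$, or $\Lambda_n=\Lambda$ and $\theta_n\to\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cont}, up to an error which is small uniformly in $(\Lambda,\theta)$, we may replace $V$ and $b$ by real trigonometric polynomials in $x$, the latter with coefficients bounded in $t$. The Dyson series of the propagators then converge in norm, uniformly in $(\Lambda,\theta)$ and $t\in I$, and we truncate them. The resulting approximation of $G_{\Lambda,\theta}$ is a finite sum of terms
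\[
\one_{k_1,\dots,k_m\in\Lambda}\int_{\R^m}F(s)\prod_{l=1}^m\bigl(e^{2is_lk_l\cdot\theta}\,e^{-is_l\Delta}e^{ik_l\cdot x}e^{is_l\Delta}\bigr)\dd s,
\]
where the $k_l\in\Gamma$ and the functions $F\in L^1(\R^m)$ do not depend on $(\Lambda,\theta)$. One factor comes from $b$ and the others from $V$, and each has its own time variable. This proves the first statement.

By diagonal extraction, we may assume that each $k\in\Gamma$ satisfies one of the following: $k\notin\Lambda_n$ for large $n$; or $|k\cdot\theta_n|\to\infty$; or $k\in\Lambda_n$ for large $n$ and $k\cdot\theta_n$ converges. The vectors of the last kind form a primitive subgroup $\Lambda$, on which $\lim k\cdot\theta_n=k\cdot\theta$ for a unique $\theta\in\lsp\Lambda$. Since $\Lambda$ is finitely generated, $\Lambda\subset\Lambda_n$ for large $n$. If the ranks agree, then $\Lambda_n=\Lambda$ and $\theta_n\to\theta$.

Consider one of the terms above at $(\Lambda_n,\theta_n)$. If all $k_l$ lie in $\Lambda$, its entries converge to those at $(\Lambda,\theta)$ by dominated convergence. Otherwise they tend to zero, because of the indicator or by the Riemann--Lebesgue lemma. The approximations have bounded norms and widths, so they converge strongly. Hence so do the Gramians.
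\end{proof}

\subsection{Unique Continuation}

We use the following published result. Let $n\ge3$ and let $V\in L^{n/2}_{\rm loc}(\R^n)$ be real. If $g\in H^2_{\rm loc}(\R^n)$ solves $-\Delta g+Vg=0$ and vanishes on a set of positive measure, then $g=0$. Indeed, $g$ has a zero of infinite order by de Figueiredo and Gossez \cite{FG}, and thus vanishes by Jerison and Kenig \cite{JK}. For our potentials, the result extends to $d\le2$ by adding dummy variables.

\begin{lemma}\label{lem:uc}
Every $G_{\Lambda,\theta}$ is injective.
\end{lemma}

\begin{proof}
If $G_{\Lambda,\theta}f=0$, then $u=\cU_{V_\Lambda,\theta}f$ vanishes almost everywhere on $\{b_\Lambda>0\}$, which has positive measure. Adding a constant to $V$, we may assume that $\cH_{V_\Lambda,\theta}\ge0$. Expand $u=\sum_{\lambda\ge0}e^{-it\lambda}f_\lambda$ along its eigenspaces.

With $\eta$ as in \eqref{eq:eta}, the function $\eta(-t)u(t,x)$ belongs to $L^2(\R\times\T)$ and has temporal spectrum in $(-\infty,0]$. For almost every $x$, it is therefore the boundary value of a function in the Hardy space of a half-plane. Such a function is zero if it vanishes on a set of positive measure. By Fubini's theorem, $u=0$ on $\R\times\omega$ for some $\omega\subset\T$ of positive measure.

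Hence $f_\lambda=\lim_{s\to\infty}s^{-1}\int_0^se^{it\lambda}u(t)\dd t$ vanishes on $\omega$. The function $g=e^{i\theta\cdot x}f_\lambda$ solves $(-\Delta+V_\Lambda-\lambda-|\theta|^2)g=0$ on $\R^d$, so $f_\lambda=0$ for all $\lambda$.
\end{proof}

\subsection{Mathematical Induction}

\begin{proof}[Proof of Theorem~\ref{thm:gram}]
We induct on the rank of $\Lambda$. In rank zero, $G_{\Lambda,\theta}$ is the positive scalar $\iint b\dd t\dd x$. Assume that $G_{\Lambda,\theta}\ge c>0$ in all ranks less than $\ell$. Suppose for contradiction that there exist $G_n=G_{\Lambda_n,\theta_n}$ of rank parameter $\ell$, that is, with $\Lambda_n$ of rank $\ell$, and unit vectors $f_n$ such that $\langle G_nf_n,f_n\rangle\to0$. Passing to one block and using \eqref{eq:gal}, we may assume that $f_n$ has frequencies in $\Lambda_n$ and that $\theta_n\in\lsp\Lambda_n$.

For $\xi\in\Gamma$, let $\Pi_\xi$ be the Fourier projector onto the ball of center $\xi$ and radius $R$, and let $N_R$ be its rank. Then $\sum_\xi\Pi_\xi=N_R$. The map $G\mapsto N_R^{-1}\sum_\xi\Pi_\xi G\Pi_\xi$ is a contraction for the operator norm. It multiplies each diagonal $\{\xi-\xi'=k\}$ by a number which tends to $1$ as $R\to\infty$. By the first part of Lemma~\ref{lem:lim}, we can fix $R$ such that
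\[
\Bigl\|G_{\Lambda,\theta}-\frac1{N_R}\sum_\xi\Pi_\xi G_{\Lambda,\theta}\Pi_\xi\Bigr\|\le\frac c4\qquad\text{for all }(\Lambda,\theta).
\]
Let $\mathcal B_n$ be the set of $\xi$ for which $\Pi_\xi G_n\Pi_\xi\ge(c/2)\Pi_\xi$ fails. Since $G_n\ge0$,
\[
\langle G_nf_n,f_n\rangle\ge\frac c{2N_R}\sum_{\xi\notin\mathcal B_n}\|\Pi_\xi f_n\|_{L^2}^2-\frac c4.
\]
Thus, for large $n$,
\begin{equation}\label{eq:bad}
\frac1{N_R}\sum_{\xi\in\mathcal B_n}\|\Pi_\xi f_n\|_{L^2}^2\ge\frac13.
\end{equation}

Consider any sequence of parameters of the form $(\Lambda_n,\theta_n+\proj_{\Lambda_n}\xi)$ with $\xi\in\mathcal B_n$, where values of $n$ may repeat. By \eqref{eq:gal}, the compressions of the corresponding Gramians to the finite-dimensional range of $\Pi_0$ have an eigenvalue at most $c/2$. The same is true of their strong limits. The induction hypothesis therefore excludes a drop of rank in Lemma~\ref{lem:lim}.

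This has two consequences. First, after extraction, $\Lambda_n=\Lambda$ is constant. Second, the vectors $\theta_n+\proj_\Lambda\xi$, with $\xi\in\mathcal B_n$, are bounded uniformly in $n$ and $\xi$.

Using \eqref{eq:gal} with elements of $\Lambda$ and extracting again, we may assume that $\theta_n\to\theta$, that $f_n\rightharpoonup f$, and that $G_n\to G_{\Lambda,\theta}$ strongly. The $\xi$ contributing to \eqref{eq:bad} now have bounded projection on $\lsp\Lambda$, and lie within distance $R$ of this subspace. They belong to a fixed finite set, so $f\ne0$. On the other hand, $\|G_nf_n\|_{L^2}^2\le2T\langle G_nf_n,f_n\rangle\to0$. Hence, for all $g\in L^2(\T)$,
\[
\langle G_{\Lambda,\theta}f,g\rangle=\lim_{n\to\infty}\langle f_n,G_ng\rangle=0.
\]
This contradicts Lemma~\ref{lem:uc}.
\end{proof}

\end{document}
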